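\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\g}{\mathfrak g}
\newcommand{\pa}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\bk}{\mathbf k}
\newcommand{\bq}{\mathbf q}
\newcommand{\bx}{\mathbf x}
\newcommand{\mm}{\mathbf m}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
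\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\fl}{\mathfrak l}
\DeclareMathOperator{\dv}{div}

\title{Inelasticity of Instanton Collisions for the Energy-Critical Yang--Mills Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that collisions of instantons are inelastic for the $SU(2)$ Yang--Mills equation on $\R^{1+4}$. We consider any number $N\ge2$ of instantons and anti-instantons with distinct velocities, each with nondegenerate curvature at infinity. This includes all instantons of charge $\pm1$. If they approach each other from a large distance, then the energy radiated before retarded time $-R$ is at least $cR^{-8}$, where $c>0$ does not depend on the initial distance. There is no symmetry assumption, and no condition on the speeds, sizes, impact parameters or orientations in the gauge group. It follows that a solution which converges to such a multi-soliton at the rate $t^{-1-\delta}$ in one time direction cannot be a pure multi-soliton in the other. The proof identifies the far field as a sum of moving dipoles, and shows that the radiation produced by their quadratic interaction cannot be cancelled by sources at the solitons.
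\end{abstract}

\maketitle

\section{Introduction}

We study collisions of solitons for the Yang--Mills equation
\begin{equation}\label{YM}
D^\mu F_{\mu\nu}=0,\qquad F_{\mu\nu}=\pa_\mu A_\nu-\pa_\nu A_\mu+[A_\mu,A_\nu],\qquad D_\mu=\pa_\mu+[A_\mu,\cdot\,],
\end{equation}
on Minkowski space $\R^{1+4}$ with signature $(-,+,+,+,+)$. The potential $A$ takes values in $\g=\mathfrak{su}(2)$, which carries an invariant inner product. We write $X=(t,x)$ and $|F|^2=\sum_{\mu<\nu}|F_{\mu\nu}|^2$. The energy $\frac12\int|F|^2dx$ is conserved and scale invariant.

A collision is called elastic if the solution consists only of solitons both before and after it. Collisions are expected to be inelastic for non-integrable equations; see \cite{MM2}. For \eqref{YM}, previous results concern equivariant solutions, whose solitons cannot move. Our goal is to treat moving solitons.

An \emph{instanton} is a smooth non-flat connection $Q$ on $\R^4$ whose curvature is square integrable and either self-dual or anti-self-dual. By \cite{U2} it extends smoothly to $\Sph^4$. The radial gauge centered at the point at infinity gives
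\begin{equation}\label{dipole}
Q=A_p+\mathcal O(|y|^{-4}),\qquad A_p:=p(\nabla G,\cdot\,),\qquad G(y):=|y|^{-2},
\end{equation}
with corresponding bounds on derivatives. The \emph{dipole} $p$ is a constant $\g$-valued $2$-form of duality opposite to that of $Q$. It is a multiple of the curvature at infinity, and is defined up to conjugation. We call $Q$ \emph{nondegenerate} if the three components of $p$ span $\g$. All instantons of charge $\pm1$ \cite{BPST} are nondegenerate, and so are the 't~Hooft instantons of every charge.

Fix $N\ge2$, distinct velocities $\ell_j\in\R^4$ with $|\ell_j|<1$, and nondegenerate instantons $Q_j$, $1\le j\le N$. Let $U_j=\gamma_j(1,\ell_j)$ be the unit timelike vectors, and let $y_j=\pi_j(X)\in\R^4$ be the spatial coordinates in the rest frame of $U_j$. The $j$-th soliton is the solution $\mathcal Q_j=\pi_j^*Q_j$ of \eqref{YM}. Its size and center are part of the choice of $Q_j$. Fix $\theta_0>0$ so that the cones $\{|y_j|\le2\theta_0t\}$, $t>0$, are disjoint and lie in $\{|x|<t\}$. Put
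\[
K_j(t)=\{x:|y_j|\le\theta_0t\},\qquad \Omega(t)=\R^4\setminus\textstyle\bigcup_jK_j(t).
\]
We measure the distance to the multi-soliton by
\[
d_\alpha(t)=\|(t+|x|)^\alpha F(t)\|_{L^2(\Omega(t))}+t^\alpha\sum_j\inf\Big(\|F-F_{\mathcal Q_j}\|_{L^2(K_j(t))}+\|A_x-\mathcal Q_{j,x}\|_{L^4(K_j(t))}\Big).
\]
Here $A_x$ is the spatial part of $A$, and the infimum is over smooth gauges for $A$ on $K_j(t)$.

\begin{problem}[Collision problem]\label{problem}
Let $L$ be large. Prescribe smooth data for \eqref{YM} at $t=L$, satisfying the Gauss constraint and $d_{1+\delta}(L)\le1$, and solve towards the past. Estimate the radiated energy
\[
\cE(R)=\lim_{t\to-\infty}\frac12\int_{|x|\ge|t|+R}|F(t,x)|^2\,dx .
\]
\end{problem}

We follow the time orientation of \cite{MM2}. After time reversal, the data describe $N$ solitons which start at mutual distances of order $L$ and collide near the origin, and $\cE(R)$ is the energy emitted before retarded time $-R$. The limit exists by monotonicity. Our main results are the following.

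\begin{theorem}[Lower bound on the radiation]\label{thm:main}
Let $0<\delta\le\frac12$. There are $c,R_0>0$, depending on $\delta$, $\theta_0$ and the solitons, with the following property. For all $L\ge R_0^{10/\delta}$ and all data as in Problem~\ref{problem}, the solution exists and is smooth on $\{t\le L,\ t+|x|\ge R_0\}$, and
\begin{equation}\label{mainbound}
\cE(R)\ge cR^{-8}\qquad\text{for }R_0\le R\le L^{\delta/10}.
\end{equation}
\end{theorem}

Thus the collision radiates at least the fixed amount $cR_0^{-8}$, although the distance from the data to the multi-soliton tends to zero as $L\to\infty$. This holds whatever happens in the collision region, including blow-up.

\begin{corollary}[No elastic collisions]\label{cor:main}
Let $A$ be a smooth solution of \eqref{YM} for large $t$, with $d_0(t)=\mathcal O(t^{-1-\delta})$ as $t\to+\infty$ for some $\delta>0$. Then $A$ extends to $\{t+|x|\ge R_0\}$ for some $R_0$, and $\cE(R)\ge cR^{-8}$ for all $R\ge R_0$. In particular $A$ is not a pure multi-soliton as $t\to-\infty$, for any number of solitons and any rate of convergence.
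\end{corollary}

\begin{remark}
Data as in Problem~\ref{problem} exist for all large $L$. Cut off $Q_j$, in the gauge \eqref{dipole}, between $|y_j|=\theta_0L$ and $2\theta_0L$, and let $B$ be the curvature of the resulting connection on $\{t=L\}$. Near the $j$-th soliton take the electric field $\pm\gamma_j*(\ell_j\wedge B)$. The Gauss constraint is then the Bianchi identity. For the correct sign, the data agree with $\mathcal Q_j$ on $K_j(L)$, and $d_{1+\delta}(L)=\mathcal O(L^{\delta-1})$.
\end{remark}

The radiation we detect has amplitude $R^{-4}$, while the field at distance $R$ from the solitons has size $R^{-2}$ in $L^2$. We never describe the solution to the higher accuracy. The proof has three ingredients.
\begin{enumerate}
\item Gauge invariant energy estimates show that, at large scales, the curvature converges to the Maxwell field of $N$ moving dipoles.
\item We test the equation against a free wave that vanishes to high order along the trajectories of the solitons. This bounds $\cE(R)$ from below by an integral of the quadratic nonlinearity, evaluated on the dipoles. The motion and deformation of the solitons do not enter.
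\item We compute the transcendental part of this integral, and show that it is nonzero for a suitable free wave.
\end{enumerate}

\textit{Limitations and possible extensions.} Corollary~\ref{cor:main} is a nonexistence statement, and it assumes a rate at one end of time; we do not know how to remove this rate. Degenerate instantons would require higher multipoles. Some hypothesis on the dipoles is needed for larger groups, since instantons in commuting subgroups do not interact. We do not prove that the exponent $8$ is sharp.

\subsection{Related work}
The closest results are those of Martel and Merle for the scalar energy-critical wave equation in five space dimensions. They constructed multi-solitons \cite{MM1,MM3} and proved that these radiate in the other time direction \cite{MM2,MM3}, under a non-cancellation condition on the parameters. Their proof combines a refined approximate solution with the channels of energy of \cite{DKM}. The formulation \eqref{mainbound} of inelasticity is theirs. Their classification theorem \cite{MM4} assumes a polynomial rate of convergence, as does Corollary~\ref{cor:main}.

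For \eqref{YM}, Krieger and Tataru \cite{KT} proved global well-posedness at small energy. Oh and Tataru developed the large data local theory \cite{OT1} and proved the threshold and bubbling theorems \cite{OT2}. In the equivariant class, Jendrej \cite{J} constructed two-bubble solutions. Jendrej and Lawrie \cite{JL1,JL2} proved inelasticity and soliton resolution for equivariant wave maps, and the method of \cite{JL2} covers equivariant Yang--Mills fields. Slow instantons have been studied in the moduli space approximation, which neglects radiation; see \cite{AS}. For interactions of instantons in the elliptic problem, see \cite{WY}. We know of no earlier inelasticity theorem for moving Yang--Mills solitons.

Several of our tools come from elsewhere. Tail coefficients are computed from integrals of the nonlinearity, evaluated on the leading far field, in \cite{BCR,LO,LX}. Our multiplier is the Morawetz vector field used in \cite{OT2}, flattened near the solitons in the spirit of \cite{MM1,MM3}. Lemma~\ref{lem:divcurl} is a covariant form of the div-curl lemma \cite{Mu}. The calculation in Lemma~\ref{lem:formula} is the reduction of a one-loop integral to its double cut, as in \cite{OPP}.

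\subsection{Organization}
Section 2 introduces the conserved currents and two lemmas on connections over annuli. Section 3 proves decay away from the solitons. Section 4 identifies the far field and relates it to $\cE(R)$. Section 5 computes the radiation of interacting dipoles, and Section 6 completes the proofs. Appendix A states the results that we quote.

\section{Preliminaries}

Implicit constants may depend on $\delta$, $\theta_0$ and the solitons, but not on $L$ or on the data.

\subsection{Conserved currents}
Let $T$ be the stress-energy tensor of $F$, and let $\cP[Y]^\mu=-T^{\mu\nu}Y_\nu$. Then $\dv\cP[Y]=-T^{\mu\nu}\pa_\mu Y_\nu$, and $\cP[Y]$ is future causal if $Y$ is. In an orthonormal frame with electric and magnetic fields $E$ and $B$,
\begin{equation}\label{trace}
T_{00}=\tfrac12(|E|^2+|B|^2),\qquad \textstyle\sum_{a=1}^4T_{aa}=|E|^2\le2T_{00}.
\end{equation}

Orient the space of the variable $y_j$ so that $Q_j$ is self-dual, and put $M_j=\frac12\int|F_{Q_j}|^2$. Let $\cC_j$ be the divergence-free vector field whose flux through a hypersurface transversal to $U_j$ is $\frac12\int\la F\wedge F\ra$, for this orientation. Set $\cJ_j=\cP[U_j]-\cC_j$. In the rest frame of $U_j$,
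\begin{equation}\label{currents}
\cC_j=\big(\tfrac12|B^+|^2-\tfrac12|B^-|^2,\,-\la(*B)_{ab},E_b\ra\big),\qquad
\cJ_j=\big(\tfrac12|E|^2+|B^-|^2,\,-2\la B^-_{ab},E_b\ra\big),
\end{equation}
where $B^\pm$ are the self-dual and anti-self-dual parts. Thus $\cJ_j$ is conserved and future causal.

On a slice $\{t=\mathrm{const}\}$ we may use $y_j$ as coordinates. Let $B_j$ be the restriction of $F$ to the slice in these coordinates, and let $E_j=\iota_{U_j}F$. Then
\begin{equation}\label{split}
F=\pi_j^*B_j+\gamma_j^{-1}dt\wedge E_j .
\end{equation}
The $t$-component of $\cJ_j$ is therefore comparable to $|\cG_j|^2:=|E_j|^2+|B_j^-|^2$. This quantity vanishes for $\mathcal Q_j$.

\subsection{Connections on annuli}
In this subsection $A$ is a smooth connection on a subset of Euclidean $\R^4$, and $\eps_0$ is a small absolute constant. We write $A\wedge A$ for $\frac12[A\wedge A]$.

\begin{lemma}[Cutting]\label{lem:cut}
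Suppose $\eta:=\|F\|_{L^2(r\le|y|\le2r)}\le\eps_0$. There is $r'\in[r,2r]$ such that, on either side of the sphere $|y|=r'$, one can replace $A$ by a connection whose curvature is supported in $r'/2\le|y|\le2r'$ and has $L^2$ norm $\mathcal O(\eta)$. The resulting connection is Lipschitz. If $A$ is defined on $|y|\le2r$, then $\frac12\int_{|y|\le r}\la F\wedge F\ra$ is within $\mathcal O(\eta^2)$ of $M_0\mathbb Z$, where $M_0$ is the energy of an instanton of charge one.
\end{lemma}

\begin{proof}
We may take $r=1$. Choose a sphere on which $F$ has $L^2$ norm $\mathcal O(\eta)$. By Theorem~\ref{thm:Uhl}(ii), the restriction $a$ of $A$ to this sphere satisfies $\|a\|_{H^1}\lesssim\eta$ in some gauge. Extend the gauge by radial parallel transport. On the chosen side, replace $A$ by the radial pullback of $a$ times a cutoff function. For the last claim, make the replacement on the outer side. The new connection is flat near infinity, so its Chern--Weil integral belongs to $M_0\mathbb Z$.
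\end{proof}

Let $F_p=dA_p$. Explicitly,
\begin{equation}\label{Fp}
F_p=-4|y|^{-4}\big(p-2\hat y\wedge\iota_{\hat y}p\big),\qquad \hat y=y/|y|,
\end{equation}
and the expression in parentheses is the reflection of $p$ in $\hat y^\perp$.

\begin{lemma}[Dipole expansion]\label{lem:neck}
Suppose $\varrho\ge4$ and $\|F\|_{L^2(1\le|y|\le2\varrho)}\le\eps_0$. Put
\[
\eta=\|F^-\|_{L^2(1\le|y|\le\varrho)}+\|F\|_{L^2(\varrho\le|y|\le2\varrho)}.
\]
Then there are a gauge and an anti-self-dual $p$ with $|p|\lesssim1$ such that, for $2\le r\le\varrho$,
\[
\|F-F_p\|_{L^2(r\le|y|\le\varrho)}+\|A-A_p\|_{L^4(r\le|y|\le\varrho)}\lesssim r^{-5/2}+\eta .
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:cut} at both ends of the annulus. This gives a connection $\tilde A$ on $\R^4$ of small energy, which we put in the Coulomb gauge of Theorem~\ref{thm:Uhl}(i). We have $\tilde F^-=f_0+f_1$, where $f_0$ is supported in $|y|\le2$, $\|f_0\|_2\lesssim\eps_0$ and $\|f_1\|_2\lesssim\eta$. Since $d^*d=2d^*d^-$ on $1$-forms,
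\[
\tilde A=\mathcal K\big(f_0+f_1-(\tilde A\wedge\tilde A)^-\big),\qquad \mathcal Kf(y)=c_0\int A_{f(y')}(y-y')\,dy',
\]
for an absolute constant $c_0$. The operator $\mathcal K$ maps $L^2$ to $\dot H^1\subset L^4$. By the Stein--Weiss inequality \cite{SW}, also $\||y|^{3/2}\mathcal Kf\|_4\lesssim\||y|^{3/2}f\|_2$.

The contraction principle gives a solution of $a=\mathcal Kf$, $f=f_0-(a\wedge a)^-$, with $\|\la y\ra^{3/2}a\|_4\lesssim\eps_0$. Subtracting the two equations yields $\|\tilde A-a\|_{\dot H^1}\lesssim\eta$. Moreover $\|\la y\ra^3f\|_2\lesssim1$, so we can put $p=c_0\int f$.

We estimate $\|\nabla(a-A_p)\|_2+\|a-A_p\|_4$ on $|y|\ge r$. The part of $f$ in $|y'|\le r/2$ contributes $\mathcal O(r^{-3})\int_{|y'|\le r/2}|y'||f|\lesssim r^{-3}(\log r)^{1/2}$. The rest of $f$ has $L^2$ norm $\mathcal O(r^{-3})$ and $L^1$ norm $\mathcal O(r^{-1})$, so it contributes $\mathcal O(r^{-3})$. Finally, $\tilde A\wedge\tilde A$ has $L^2$ norm $\mathcal O((r^{-2}+\eta)^2)$ on $|y|\ge r$.
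\end{proof}

\section{Decay away from the solitons}

In this section $A$ is the solution of Problem~\ref{problem}. We use the notation
\[
\Omega_r(t)=\{x:|y_j|\ge r\text{ for all }j\},\qquad \Gamma_\theta=\textstyle\bigcup_j\{t>0,\ |y_j|<\theta t\},
\]
\[
h(t)=\int_{\Omega(t)}|F|^2+\sum_j\int_{K_j(t)}|\cG_j|^2,\qquad m(t)=t^{-4}+L^{-\delta}t^{-2-\delta}.
\]
By hypothesis $h(L)\lesssim L^{-2-2\delta}$, and the total energy is bounded.

\begin{proposition}\label{prop:decay}
There is $T_0$ such that, for $L\ge T_0$, the solution is smooth on $[T_0,L]\times\R^4$ and on $\{t\le L,\ t+|x|>2T_0\}$. It has the following properties.
\begin{enumerate}
\item[(a)] For $T_0\le t\le L$ and $r>0$, we have $h(t)\lesssim m(t)$ and $\int_{\Omega_r(t)}|F|^2\lesssim r^{-4}+m(t)$.
\item[(b)] For $t\le L$, $v>2T_0$ and $0<\theta\le\theta_0$, the energy at time $t$ in $\{t+|x|\ge v\}\setminus\Gamma_\theta$ is $\mathcal O\big(\theta^{-4}m(\max(t,v))\big)$.
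\item[(c)] Take any sequence of such solutions, and times $t_n\le L_n$ with $t_n\to\infty$. For each $r$ there are gauges in which $B_j(t_n)\to F_{Q_j}$ in $L^2(|y_j|\le r)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a small $\eps_1>0$. Choose $R_*$ so that the energy of each $Q_j$ in $|y|\ge R_*/2$ is much smaller than $\eps_1$. Assume that the solution exists on $[T,L]$, where $T\ge T_0$, and that
\begin{equation}\label{boot}
\int_{\Omega_{R_*}(t)}|F|^2\le\eps_1\qquad\text{for }T\le t\le L .
\end{equation}
At $t=L$ this holds with $\eps_1/2$. Let $H=\sup_{[T,L]}h/m$ and $\bar h=h+t^{-4}$.

\emph{Step 1: consequences of \eqref{boot}.} Lemma~\ref{lem:neck}, rescaled by $R_*$, gives
\begin{equation}\label{necks}
\int_{\Omega_r(t)}|F|^2\lesssim r^{-4}+h(t).
\end{equation}
The multiple of $M_0$ in Lemma~\ref{lem:cut} is locally constant in $t$ and $r$, and it equals $M_j$ at $t=L$. So, for $R_*\le r\le\theta_0t$,
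\begin{equation}\label{charge}
\Big|\tfrac12\int_{|y_j|\le r}\la B_j\wedge B_j\ra-M_j\Big|\lesssim\int_{r\le|y_j|\le2r}|F|^2 .
\end{equation}
Let $\chi_j$ be a cutoff in $y_j/t$, supported in $K_j(t)$ and equal to $1$ for $|y_j|\le\theta_0t/2$. Let $\tilde h(t)$ be the flux of $(1-\sum\chi_j)\cP[\pa_t]+\sum\chi_j\cJ_j$ through the slice at time $t$. By \eqref{necks}, $\tilde h+t^{-4}\approx\bar h$ and $|\tilde h'|\lesssim\bar h/t$. Hence
\begin{equation}\label{doubling}
\bar h(t)\approx\bar h(t')\qquad\text{whenever }t\approx t'.
\end{equation}

\emph{Step 2: the multiplier.} Given a small $\eps>0$, choose $0<\theta_1<\theta_2\ll\min(\eps,\theta_0)$ and a function $0\le k(\theta)\le1$ such that $k=0$ for $\theta\le\theta_1$, $k=1$ for $\theta\ge\theta_2$, and $|\theta k'|+|\theta^2k''|\le\eps$. Inside the future light cone let $\rho=(t^2-|x|^2)^{1/2}$. Near the $j$-th ray $\R_+U_j$ put $s=-U_j\cdot X$ and
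\[
\tau=s-k(|y_j|/s)(s-\rho),
\]
and elsewhere put $\tau=\rho$. Let $Y=-\nabla\tau$. We call $\{|y_j|\le\theta_1s\}$ the flat region; there $Y=U_j$. We claim that
\begin{equation}\label{deform}
T^{\mu\nu}\pa_\mu Y_\nu\le\kappa\,T(Y,Y)/\tau,\qquad \kappa:=2+\delta/2 .
\end{equation}
Where $\tau=\rho$, the tensor $\rho\,\pa Y$ is the metric on $Y^\perp$, so this follows from \eqref{trace}. Near the ray we have $s-\rho=|y_j|^2/2s+\mathcal O(|y_j|^4/s^3)$. Thus $Y=U_j+\mathcal O(\eps)$, and $s\,\pa Y$ is $k$ times the metric on $U_j^\perp$, up to $\mathcal O(\eps)$. This proves \eqref{deform} for small $\eps$, which we now fix.

\emph{Step 3: the bound on $H$.} Let $c_1>0$ be small, let $2T\le\sigma\le c_1L$, and put $\Sigma_\sigma=\{\tau=\sigma,\ t\le L\}$. Define $w(\sigma)\ge0$ as the flux of $\cP[Y]$ through the non-flat part of $\Sigma_\sigma$, plus half the flux of each $\cJ_j$ through the corresponding flat part.

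We first bound the flux of $\cP[Y]$ through $\Sigma_\sigma$ from below. Consider the hyperplanes through $\sigma U_j$ that interpolate between $\{t=\gamma_j\sigma\}$ and $\{s=\sigma\}$. On each of them, the annulus $r\le|y_j|\le2r$ lies in the domain of dependence of
\begin{equation}\label{annuli}
\{t=\gamma_j\sigma,\ r/C\le|y_j|\le Cr\}.
\end{equation}
By Lemma~\ref{lem:cut} and continuity, the flux of $\cC_j$ through $\{s=\sigma,\ |y_j|\le r\}$ differs from $M_j$ by at most a constant times the energy in \eqref{annuli}.

Let $K$ be a large integer, and take $T_0$ large in terms of $K$. The sets \eqref{annuli} with $r=2^{-i}\theta_1\sigma$, $1\le i\le K$, have bounded overlap. By \eqref{necks}, one of them has energy at most $b\,m(\sigma)$, where
\[
b=C_K+CH/K .
\]
Only the constant $C_K\ge1$ depends on $K$. We use $\cP[U_j]=\cJ_j+\cC_j$ for $|y_j|\le r$. On the rest of the flat part, \eqref{currents} shows that the flux of $\cP[U_j]$ is at least half that of $\cJ_j$. So the flux of $\cP[Y]$ through $\Sigma_\sigma$ is at least $\sum M_j+w(\sigma)-Cb\,m(\sigma)$.

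Now apply the divergence theorem on the compact set $\{\tau\ge\sigma,\ t\le L\}$. On its top face $|Y|\lesssim L/\sigma$. By \eqref{necks} and \eqref{charge}, the flux through that face is $\sum M_j+\mathcal O(\bar h(L)L/\sigma)$, and $\bar h(L)L/\sigma\lesssim m(\sigma)$. The bulk term vanishes in the flat regions. Its integral over $\tau\ge c_1L$ is $\mathcal O(\bar h(L))$, by \eqref{necks} and \eqref{doubling}. From \eqref{deform} and the coarea formula we obtain
\[
w(\sigma)\le Cb\,m(\sigma)+\kappa\int_\sigma^{c_1L}w(\sigma')\frac{d\sigma'}{\sigma'} .
\]
Since $\int_\sigma^\infty m(\sigma')\,d\sigma'/\sigma'\le m(\sigma)/(2+\delta)$ and $\kappa<2+\delta$, it follows that $w\lesssim b\,m$.

Fix $a<1$ such that the cones $\{|y_j|\le2\theta_0t\}$ lie in $\{|x|<at\}$. Let $h_{\rm in}(t)$ be the part of $h(t)$ coming from $|x|\le at$. The coarea formula gives $t^{-1}\int_t^{2t}h_{\rm in}\lesssim b\,m(t)$ for $CT\le t\le L/C$. For the remaining part we use $\cP[\pa_t]$ with a cutoff in $|x|/t$, and get
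\[
\int_{|x|\ge at}|F(t)|^2\lesssim h(L)+\int_t^Lh_{\rm in}(t')\frac{dt'}{t'}\lesssim b\,m(t).
\]
Here the times $t'\approx L$ are handled by \eqref{doubling}. The same estimate \eqref{doubling} removes the time average and covers both ends of $[T,L]$. Thus $H\lesssim C_K+H/K$. Taking $K$ large gives $H\lesssim1$, which with \eqref{necks} proves (a) on $[T,L]$.

\emph{Step 4: closing the bootstrap.} Let $\varphi\in C_c^\infty(\R^4)$ be a function of $y_j$. By \eqref{currents}, $|\cC_j^\mu\pa_\mu\varphi|\lesssim|\nabla\varphi||E_j||F|$. Also $\int_t^Lm^{1/2}\lesssim t^{-\delta/2}$, and $|B_j|^2dy=\la B_j\wedge B_j\ra+2|B_j^-|^2dy$. Conservation of $\cC_j$ therefore gives, for large $t$,
\begin{equation}\label{density}
\Big|\int\varphi\,\big(|B_j(t)|^2-|F_{Q_j}|^2\big)\,dy\Big|\lesssim_\varphi t^{-\delta/2}.
\end{equation}
By \eqref{charge}, $\int_{K_j(t)}|B_j|^2dy=2M_j+\mathcal O(h)$. Take $\varphi$ equal to $1$ on $|y|\le R_*/2$ and supported in $|y|\le R_*$. For large $T_0$ we obtain \eqref{boot} with $\eps_1/2$.

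Applying \eqref{density} to finitely many bump functions shows that all balls of some fixed radius carry small energy. By Theorem~\ref{thm:OT}, the solution and \eqref{boot} continue down to $T_0$. The energy in $\{t=T_0,\ |x|>T_0\}$ is small, so the same theorem gives the solution on its domain of dependence.

\emph{Step 5: proof of (b) and (c).} For $t\ge v/2$, (b) follows from (a). For $t\le v/2$, the region lies in the domain of dependence of $\{t=v/2,\ |x|\ge v/2\}$ if $v\le2L$, and of $\{t=L,\ |x|\ge v-L\}$ otherwise. We use (a) in the first case and $d_{1+\delta}(L)\le1$ in the second.

For (c), extend the gauge in the definition of $d_{1+\delta}(L)$ to $|y_j|\le r$ by the condition $\iota_{U_j}A=0$. In the coordinates $(t,y_j)$ we have $\pa_tA_y=\gamma_j^{-1}E_j$. Hence $A_y(t_n)\to Q_j$ in $L^2(|y_j|\le r)$, and the curvatures converge weakly. By \eqref{density}, they converge strongly.
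\end{proof}

\section{The far field and the radiated energy}

In this section we fix a sequence of solutions of Problem~\ref{problem}, and numbers $R_n\to\infty$ with $R_n\le L_n^{\delta/10}$. We often omit the index $n$. Put
\[
\eps=R^{-2},\qquad A_n(X)=R^3A(RX),\qquad F_n(X)=R^4F(RX).
\]
Then $\eps A_n$ solves \eqref{YM} and has curvature $\eps F_n$. Note that $L^{-\delta}\le R^{-10}$ and $L\ge R^{20}$.

\subsection{Choice of gauge}
Let $Z=\pa_t+\mathbf w\cdot\nabla_x$, where $\mathbf w=\psi_0(t)\psi_1(|x|/t)\,x/|x|$. Here $0\le\psi_0\le1$ is smooth, vanishes for $t\le\frac14$, and equals $1$ for $t\ge\frac12$. The function $\psi_1$ is smooth, bounded, concave and nondecreasing, with $\psi_1(r)=r$ for $r\le1$. Let $\Psi_{s,t}$ be the flow of $Z$ from time $t$ to time $s\ge t$.

Along this flow $t+|x|$ grows at rate at least $1$, and the sets $\{t+|x|>1\}\setminus\Gamma_\theta$ are forward invariant. The matrix $\nabla\mathbf w$ is symmetric and nonnegative, and its largest eigenvalue has multiplicity at least three. Hence $\|D\Psi_{s,t}\|^2\le\det D\Psi_{s,t}$. In other words,
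\begin{equation}\label{contraction}
\Psi_{s,t}^*\text{ does not increase the $L^2$ norm of $1$-forms.}
\end{equation}

\begin{lemma}\label{lem:gauge}
Let $\theta_L=2L^{-1/4}$. There is a gauge on $\{t\le L/R,\ t+|x|>1\}\setminus\Gamma_{\theta_L}$ in which $\iota_ZA_n=0$. For $\theta_L\le\theta\le\theta_0$, the norms on the slices of $\{t+|x|>1\}\setminus\Gamma_\theta$ satisfy
\begin{equation}\label{AF}
\|A_n(t)\|_2\lesssim\theta^{-2}\big(\max(t,1)^{-1}+R^{-4}\big),\qquad\|F_n(t)\|_2\lesssim\theta^{-2}\big(\max(t,1)^{-2}+R^{-4}\big).
\end{equation}
\end{lemma}

\begin{proof}
The bound on $F_n$ is Proposition~\ref{prop:decay}(b). On the original slice $t=L$, use Lemma~\ref{lem:cut} with $r=L^{3/4}$ to remove each soliton. The resulting connection $\tilde a$ on $\R^4$ has small energy, and $\||x|\tilde F\|_2\lesssim L^{-\delta}$. In the Coulomb gauge,
\[
\tilde a=d^*(-\Delta)^{-1}(\tilde F-\tilde a\wedge\tilde a).
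\]
The map $a\mapsto d^*(-\Delta)^{-1}[\tilde a\wedge a]$ has small norm on both $L^4$ and $L^2$. By Hardy's inequality, $\|\tilde a\|_2\lesssim\||x|\tilde F\|_2\lesssim L^{-\delta}$.

Rescale this gauge and transport it along $Z$. The spatial part of $A_n$ then satisfies
\begin{equation}\label{transport}
A_n(t)=\Psi_{S,t}^*A_n(S)-\int_t^S\Psi_{s,t}^*(\iota_ZF_n)(s)\,ds ,
\end{equation}
and its time component is determined by $\iota_ZA_n=0$. Take $S=L/R$. At time $s$ the flow lies in $s+|x|\ge1+s-t$. The bound on $A_n$ now follows from \eqref{contraction} and Proposition~\ref{prop:decay}(b).
\end{proof}

\subsection{The limiting field}
After passing to a subsequence, $(A_n,F_n)\rightharpoonup(A_\infty,F_\infty)$ in $L^2_{\rm loc}$ on $\{t+|x|>1\}$ minus the rays $\R_+U_j$. The limit $F_\infty$ solves the linear Maxwell equations there.

\begin{lemma}\label{lem:limit}
There are $2$-forms $p_j$, conjugate to the dipoles of the $Q_j$, with the following property. Let
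\begin{equation}\label{A0}
A^0=\textstyle\sum_j\pi_j^*A_{p_j},\qquad F^0=dA^0 .
\end{equation}
Then $F_\infty=F^0$ and $A_\infty=A^0+d\chi$ on $\{t+|x|>2\}$ minus the rays, where $\chi$ is bounded and vanishes for $|x|\le t$.
\end{lemma}

\begin{proof}
By \eqref{YM} and the Bianchi identity, $F_n$ is equicontinuous in $t$ with values in distributions. So $F_n(t)\rightharpoonup F_\infty(t)$ for every $t>1$.

Fix $t>1$ and $j$. Apply Lemma~\ref{lem:neck}, rescaled by $R_*$, to the original solution at time $Rt$. Let $p_n$ be the resulting dipole. Compare with Proposition~\ref{prop:decay}(c) and \eqref{dipole} on a fixed annulus $r\le|y_j|\le2r$. By \eqref{Fp}, the distance from $p_n$ to the conjugacy class of the dipole of $Q_j$ is $\mathcal O(r^{-1/2})+o(1)$. Since $r$ is arbitrary, this distance tends to zero.

Now consider a rescaled annulus $\theta\le|y_j|\le\theta_0t$. There the connection is $\mathcal O(\eps)$ in $L^2$, both in the gauge of Lemma~\ref{lem:neck} and in that of Lemma~\ref{lem:gauge}. The transformation between the two gauges thus converges to a constant along a subsequence. We obtain $p_j(t)$ in the required conjugacy class with
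\[
\|B_j-F_{p_j(t)}\|_{L^2(K_j(t))}+\|E_j\|_{L^2(K_j(t))}\lesssim t^{-2},
\]
where $B_j$ and $E_j$ now refer to $F_\infty$.

The equation $dF_\infty=0$ gives $\pa_tB_j=\gamma_j^{-1}d_yE_j$. Test this against $F_{p_j(t)-p_j(t')}$, cut off to $|y_j|\approx r$. We find $r^{-2}|p_j(t)-p_j(t')|\lesssim1+r^{-1}|t-t'|$. Letting $r\to0$ shows that $p_j$ is constant.

By \eqref{split}, $F_\infty-F^0$ has norm $\mathcal O(t^{-2})$ in $L^2(\R^4)$. It solves Maxwell's equations across the rays, because a cutoff at distance $r$ from a point of $\R^4$ has gradient $\mathcal O(r)$ in $L^2$. Its energy is therefore constant, hence zero. So $F_\infty=F^0$ for $t>1$, and on $\{t+|x|>2\}$ by finite speed of propagation.

Let $\chi(X)$ be the integral of $\iota_ZA^0$ along the forward trajectory of $Z$ from $X$. In $\{t+|x|>2,\ |x|\le t\}$ we have $Z=X/t$, so $\iota_ZA^0=0$. Elsewhere in $\{t+|x|>2\}$ we have $|A^0|\lesssim|X|^{-3}$. Thus $\chi$ has the stated properties. Pass to the limit $n\to\infty$ in \eqref{transport}, subtract Cartan's formula for $A^0$, and let $S\to\infty$. The terms at time $S$ tend to zero by \eqref{contraction} and \eqref{AF}. What remains is $A_\infty-A^0=d\chi$.
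\end{proof}

\begin{lemma}[Convergence of the quadratic terms]\label{lem:divcurl}
Let $H_n$ be $F_n$ or $*F_n$. Then $[A_n\wedge H_n]\to[A_\infty\wedge H_\infty]$ in distributions, away from the rays.
\end{lemma}

\begin{proof}
Let $D=d+\eps[A_n,\cdot\,]$, so that $DH_n=0$. Fix $\xi\in\g$ and a mollifier $\varphi_\sigma$ on $\R^{1+4}$ at scale $\sigma$. Define
\[
e(X)=\int\varphi_\sigma(X')\,\Pi(X,X')\xi\,dX',
\]
where $\Pi(X,X')$ is parallel transport along the segment from $X+X'$ to $X$. The covariant derivative of $\Pi\xi$ in $X$ is
\[
\eps\,\Pi[A_n(X+X'),\xi]+\mathcal O\Big(\eps|X'|\int_0^1|F_n(X+sX')|\,ds\Big).
\]
Also $|\Pi-1|\lesssim\eps|X'|\int_0^1|A_n(X+sX')|\,ds$. Hence, in $L^2_{\rm loc}$ and for even $\varphi_\sigma$,
\[
\eps^{-1}(e-\xi)=\mathcal O(\sigma),\qquad\eps^{-1}De=[\varphi_\sigma*A_n,\xi]+\mathcal O(\sigma)+\mathcal O_\sigma(\eps).
\]
Since $DH_n=0$ and $D\xi=\eps[A_n,\xi]$,
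\[
\la[A_n,\xi]\wedge H_n\ra=\eps^{-1}\la De\wedge H_n\ra+\eps^{-1}d\la\xi-e,H_n\ra .
\]
For fixed $\sigma$, the sequence $\varphi_\sigma*A_n$ converges strongly. We let $n\to\infty$ and then $\sigma\to0$.
\end{proof}

\subsection{Testing against free waves}

\begin{definition}
A free wave $\Phi$ is \emph{admissible} if it has the form
\begin{equation}\label{Phi}
\Phi(t,x)=\int_{\Sph^3}\phi(t+x\cdot\omega,\omega)\,d\omega,\qquad\phi\in C_c^\infty((2,\infty)\times\Sph^3),\qquad\int\phi(s,\omega)\,ds=0,
\end{equation}
and if $\pa^\alpha\Phi=0$ on each ray $\R_+U_j$ for $|\alpha|\le5$.
\end{definition}

Such a wave is supported in $\{t+|x|>2,\ t-|x|<C\}$. Write $n=(1,-\omega)$, and let $\hat\phi$ be the Fourier transform in $s$. Then
\begin{equation}\label{PhiFourier}
\Phi(X)=\frac1{2\pi}\iint\hat\phi(\lambda,\omega)e^{-\ii\lambda n\cdot X}\,d\lambda\,d\omega .
\end{equation}
Since $\hat\phi(0,\omega)=0$, the wave has finite energy. Stationary phase gives $|\pa\Phi|\lesssim\la X\ra^{-3/2}$.

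The current generated by the dipoles \eqref{A0} is
\begin{equation}\label{J}
J_\nu=-2[A^{0\,\lambda},\pa_\lambda A^0_\nu]+[A^{0\,\lambda},\pa_\nu A^0_\lambda].
\end{equation}
It is homogeneous of degree $-7$, and it is $\mathcal O(|y_j|^{-7})$ near the $j$-th ray. For admissible $\Phi$ the integral
\[
I_{\mu\nu}(\Phi)=\int(J_\nu\pa_\mu\Phi-J_\mu\pa_\nu\Phi)\,dX
\]
converges absolutely.

\begin{proposition}\label{prop:test}
For admissible $\Phi$ we have $|I_{\mu\nu}(\Phi)|\le C_\Phi\liminf_nR_n^4\,\cE_n(R_n)^{1/2}$.
\end{proposition}

\begin{proof}
Fix $\mu$ and $\nu$. For a $2$-form $f$ define
\[
V^\lambda(f)=f_{\mu\nu}\pa^\lambda\Phi+\delta^\lambda_\mu f_{\nu\sigma}\pa^\sigma\Phi+\delta^\lambda_\nu f_{\sigma\mu}\pa^\sigma\Phi+f^\lambda{}_\nu\pa_\mu\Phi-f^\lambda{}_\mu\pa_\nu\Phi .
\]
Because $\Box\Phi=0$, the second derivatives of $\Phi$ cancel in the divergence:
\[
\dv V(f)=V^\lambda(\pa_\lambda f)=(df)_{\lambda\mu\nu}\pa^\lambda\Phi+\pa^\lambda f_{\lambda\nu}\pa_\mu\Phi-\pa^\lambda f_{\lambda\mu}\pa_\nu\Phi .
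\]
By \eqref{YM} and the Bianchi identity, it follows that
\[
\dv V(F_n)=\eps\,\mathcal B(A_n,F_n),\qquad\mathcal B(A,F):=-V^\lambda([A_\lambda,F]).
\]
Multiply by a cutoff $\zeta_n$ which vanishes on $\Gamma_{\theta_L}$ and equals $1$ outside $\Gamma_{2\theta_L}$. Integrate over $-S\le t\le L/R$ and let $S\to\infty$. The boundary term in the past is $\mathcal O(R^2\cE(R)^{1/2})$. The one at $t=L/R$ is $\mathcal O(R^2L^{-1})$. The term containing $\pa\zeta_n$ is $\mathcal O(R^2\theta_L^4)$, since $\|F_n(t)\|_2\lesssim R^2$ and $\pa\Phi=\mathcal O(|y_j|^5)$. Therefore
\begin{equation}\label{testbound}
\Big|\int\zeta_n\mathcal B(A_n,F_n)\Big|\lesssim R^4\cE(R)^{1/2}+o(1).
\end{equation}

By \eqref{AF}, the set $\Gamma_{2\theta}\setminus\Gamma_\theta$ contributes $\mathcal O(\theta^{-4}\theta^5)$ to this integral. The set $|X|\ge S$ contributes $\mathcal O(S^{-1/2})$, by the decay of $\pa\Phi$. Both bounds are uniform in $n$. Moreover $\mathcal B(A,F)$ is a linear combination of components of $[A\wedge F]$ and $[A\wedge*F]$. By Lemmas~\ref{lem:limit} and \ref{lem:divcurl}, the integral in \eqref{testbound} converges to $\int\mathcal B(A^0+d\chi,F^0)$.

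Finally, $F^0$ solves Maxwell's equations and $\pa^\lambda A^0_\lambda=0$. With $C_{\alpha\beta}=[A^0_\alpha,A^0_\beta]$, this gives
\[
\mathcal B(d\chi,F^0)=-\dv V([\chi,F^0]),\qquad\mathcal B(A^0,F^0)=\dv V(C)+J_\nu\pa_\mu\Phi-J_\mu\pa_\nu\Phi .
\]
Neither $V([\chi,F^0])$ nor $V(C)$ has flux at infinity or at the rays. So the limit equals $I_{\mu\nu}(\Phi)$.
\end{proof}

\section{The radiation of interacting dipoles}

This section proves the following statement about the explicit field \eqref{A0}.

\begin{proposition}\label{prop:nonzero}
Suppose $N\ge2$, the velocities are distinct, and the components of each $p_j$ span $\g$. Then $I_{\mu\nu}(\Phi)\ne0$ for some $\mu,\nu$ and some admissible $\Phi$.
\end{proposition}

We have $J=\sum_jJ^{jj}+\sum_{l<j}J^{lj}$, where $J^{jj}$ is quadratic in $p_j$, and $J^{lj}$ contains all terms bilinear in $p_l$ and $p_j$. The current $J^{jj}$ is invariant under translation along $U_j$, while $\int_\R\pa\Phi(X+sU_j)\,ds=0$ by \eqref{Phi}. So only the cross terms contribute to $I_{\mu\nu}$.

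We group the pairs according to the line through their velocities. Let $\fl\subset\R^4$ be a line containing at least two velocities, and write $j\in\fl$ if $\ell_j\in\fl$. Choose Lorentz coordinates $(t,z,\bx)\in\R\times\R\times\R^3$ such that, for $j\in\fl$,
\[
U_j=(\cosh\eta_j,\sinh\eta_j,0).
\]
Put $S_j=(\sinh\eta_j,\cosh\eta_j,0)$ and $z_j=S_j\cdot X$, so that $|y_j|^2=z_j^2+|\bx|^2$. Since $p_j$ is self-dual or anti-self-dual, there are $\sigma_j=\pm1$ and $P_j\in\R^3\otimes\g$ with
\begin{equation}\label{pj}
p_j(\kappa S_j+\bq,\cdot\,)=\kappa P_j-(P_j\cdot\bq)S_j+\sigma_jP_j\times\bq .
\end{equation}
The components $P_j^1,P_j^2,P_j^3$ form a basis of $\g$. Write a future null vector as $k=(|\bk|\cosh\eta_0,|\bk|\sinh\eta_0,\bk)$, when $\bk\ne0$. Define
\begin{equation}\label{angles}
c_j=\cosh(\eta_j-\eta_0),\qquad u_j=\tanh(\eta_j-\eta_0)=\cos\vartheta_{\fl,j},\qquad0<\vartheta_{\fl,j}<\pi .
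\end{equation}
Taking $k=n=(1,-\omega)$ makes these quantities, and $|\bk_\fl|:=|\bk|$, functions of $\omega\in\Sph^3$. Fix a small ball $O\subset\Sph^3$ on whose closure no $\bk_\fl$ vanishes.

\subsection{The tail coefficient}
For $l\ne j$ in $\fl$, and complex vectors $q_l\perp U_l$ and $q_j\perp U_j$, put $W_l=p_l(q_l,\cdot\,)$ and $W_j=p_j(q_j,\cdot\,)$. The symbol of $J^{lj}$ is
\begin{equation}\label{symbol}
\cN_{lj}=-2[W_l\cdot q_j,W_j]+2[W_l,W_j\cdot q_l]+[W_l^\lambda,W_{j\lambda}](q_j-q_l).
\end{equation}
It is symmetric in $l$ and $j$. The equations
\begin{equation}\label{circle}
q_l+q_j=k,\qquad q_l\cdot q_l=q_j\cdot q_j=0
\end{equation}
define a complex circle, invariant under rotations about $\bk$. Let $\overline{\cN}_{lj}(k)$ be the average of $\cN_{lj}$ over these rotations of $(q_l,q_j)$ on the circle. It is a rational function of $k$. Set
\[
\rho_{\fl,l}=\sum_{j\in\fl,\ j\ne l}\frac{\overline{\cN}_{lj}}{\sinh(\eta_j-\eta_l)} .
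\]

\begin{lemma}\label{lem:formula}
If $\Phi$ is admissible and $\phi$ is supported in $(2,\infty)\times O$, then
\[
I_{\mu\nu}(\Phi)=12\iint s^{-4}\phi(s,\omega)\,\Theta_{\mu\nu}(\omega)\,ds\,d\omega ,
\]
where $\Theta$ does not depend on $\Phi$, and
\begin{equation}\label{Theta}
\Theta=-\pi^2\sum_\fl\sum_{l\in\fl}\frac{\vartheta_{\fl,l}}{|\bk_\fl|}\,n\wedge\rho_{\fl,l}(n)+(\text{a rational function of }\omega).
\end{equation}
\end{lemma}

\begin{proof}
Fix a pair $l,j$. For $h>0$ the function $J^{lj}1_{|\bx|>h}$ is integrable, with $L^1$ norm $\mathcal O(h^{-2})$. Let $\hat J_h(k)$ be its integral against $e^{-\ii k\cdot X}$. Write $k=\kappa_lS_l+\kappa_jS_j+\bk$. On the future null cone, $|\kappa_l|$ and $|\kappa_j|$ are linear functions of $k$. We integrate first in $z_l$ and $z_j$, using
\[
\int\frac{e^{-\ii\kappa z}\,dz}{z^2+|\bx|^2}=\pi Y_\kappa(\bx),\qquad Y_\kappa(\bx):=\frac{e^{-|\kappa||\bx|}}{|\bx|}.
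\]
This gives $\hat J_h(k)=-\ii\pi^2|\sinh(\eta_j-\eta_l)|^{-1}\mathcal I_h(\cN_{lj})$. Here $q_l=\kappa_lS_l+\bq_l$ and $q_j=\kappa_jS_j+\bq_j$, and for a polynomial $\cN(\bq_l,\bq_j)$ we define
\[
\mathcal I_h(\cN)=\int_{|\bx|>h}e^{-\ii\bk\cdot\bx}\,\cN(-\ii\nabla_\bx,-\ii\nabla_{\bx'})Y_{\kappa_l}(\bx)Y_{\kappa_j}(\bx')\big|_{\bx'=\bx}\,d\bx .
\]

The functional $\mathcal I_h$ has three properties. It vanishes on multiples of $\bq_l^2+\kappa_l^2$ and of $\bq_j^2+\kappa_j^2$. It is invariant under rotations about $\bk$. On multiples of a component of $\bq_l+\bq_j-\bk$, it is an integral over $|\bx|=h$; such an integral has a Laurent expansion in $h$, with coefficients polynomial in $\bk$, $|\kappa_l|$ and $|\kappa_j|$.

Substitute $\bq_j=\bk-\bq_l$ in $\cN$ and average over rotations. The result is a polynomial in $\bq_l^2$ and $\bq_j^2$, with coefficients rational in $k$. Hence $\mathcal I_h(\cN)$ equals $\overline{\cN}\,\mathcal I_h(1)$ plus a Laurent series with rational coefficients. Moreover
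\[
\mathcal I_h(1)=\frac{4\pi}{|\bk|}\arctan\frac{|\bk|}{|\kappa_l|+|\kappa_j|}+\mathcal O(h).
\]
Solving for $\kappa_l$ and $\kappa_j$ gives
\begin{equation}\label{kappas}
\kappa_l=-g|\bk|/c_l,\qquad\kappa_j=g|\bk|/c_j,\qquad g:=\frac1{u_j-u_l}=\frac{c_lc_j}{\sinh(\eta_j-\eta_l)} .
\end{equation}
Since $1/c_j=\sin\vartheta_{\fl,j}$, the arctangent equals $\frac12|\vartheta_{\fl,l}-\vartheta_{\fl,j}|$. Thus, uniformly for $\omega\in O$ and $h>0$,
\[
\hat J_h(n)=h^{-2}J_{(2)}+h^{-1}J_{(1)}+J_{(0)}+\mathcal O(h),\qquad
J_{(0)}=-2\ii\pi^3\frac{(\vartheta_{\fl,l}-\vartheta_{\fl,j})\overline{\cN}_{lj}}{|\bk|\sinh(\eta_j-\eta_l)}+\text{rational}.
\]

The current is odd and homogeneous, so $\hat J_h(\lambda n)=\lambda|\lambda|\hat J_{|\lambda|h}(n)$. Insert \eqref{PhiFourier} in the contribution of $J^{lj}1_{|\bx|>h}$ to $I_{\mu\nu}$. This contribution converges as $h\to0$, by dominated convergence. The terms in $h^{-2}$ and $h^{-1}$ must therefore vanish, and the limit is
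\[
-\frac{\ii}{2\pi}\iint\hat\phi(\lambda,\omega)|\lambda|^3(n\wedge J_{(0)})_{\mu\nu}\,d\lambda\,d\omega .
\]
We sum over pairs and use $\int\hat\phi\,|\lambda|^3d\lambda=12\int s^{-4}\phi\,ds$.
\end{proof}

\subsection{Absence of cancellation}

\begin{lemma}\label{lem:algebra}
For each line $\fl$ there is $l\in\fl$ such that $k\wedge\rho_{\fl,l}(k)$ is not identically zero.
\end{lemma}

\begin{proof}
\emph{Step 1: the symbol on the circle.} Normalize $|\bk|=1$, and boost in $(t,z)$ so that $k=(1,0,\bk)$. Then $S_j=c_j(u_j,1,0)$. Let $(e_1,e_2,e_3)$ be a positive orthonormal basis of $\R^3$ with $e_3=\bk$. Put
\[
\mm=\mm(\psi)=e_1\cos\psi+e_2\sin\psi,\qquad\mm'=\bk\times\mm,\qquad\zeta=(0,1,\ii\mm).
\]
By \eqref{kappas}, the circle \eqref{circle} is given by $q_l=-g(u_lk+\zeta)$ and $q_j=g(u_jk+\zeta)$.

Let $\alpha_j=\sigma_j\vartheta_{\fl,j}$, so that $u_j=\cos\alpha_j$, and let $v_j=\sin\alpha_j=\sigma_j/c_j$. Evaluating \eqref{pj} for $P_j=\bk,\mm,\mm'$ shows that, modulo multiples of $q_j$,
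\[
p_j(u_jk+\zeta,\cdot\,)\equiv c_ja_j\hat e_j,\qquad a_j=P_j\cdot\big(\bk+\ii\mm(\psi-\alpha_j)\big),\qquad\hat e_j=(-u_j^2,-u_j,v_j^2\bk+\ii v_j\mm').
\]
We have $\hat e_j\cdot k=1$ and $\hat e_j\cdot q_j=0$. Since $q_l\cdot q_j=0$, replacing $W_l$ by $q_l$, or $W_j$ by $q_j$, in \eqref{symbol} produces a multiple of $k$. So, modulo $k$,
\[
\cN_{lj}\equiv-2g^2c_lc_j[a_l,a_j]\big(\hat e_l-\hat e_j+g(\hat e_l\cdot\hat e_j)\zeta\big).
\]
Put $d=\eta_j-\eta_l$ and
\[
b=g\big(1-\cos(\alpha_l-\alpha_j)\big)=\frac{\cosh d-\sigma_l\sigma_j}{\sinh d}.
\]
The addition formulas give $g\,\hat e_l\cdot\hat e_j=b\cos(\alpha_l+\alpha_j)$ and $v_l-v_j=b\sin(\alpha_l+\alpha_j)$. The vector $e_+=e_1+\ii e_2$ is orthogonal to $k$, and we obtain
\[
\cN_{lj}\cdot e_+=-2\ii g^2c_lc_j\,b\,[a_l,a_j]\,e^{\ii(\psi+\alpha_l+\alpha_j)} .
\]
Averaging in $\psi$ and summing over $j$ yields $\rho_{\fl,l}\cdot e_+=c_l^3e^{\ii\alpha_l}\mathcal M(e_3,e_+)$. Here $\mathcal M$ is the bilinear form
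\[
\mathcal M(e,e')=\sum_{j\ne l}w_jc_j^3e^{\ii\alpha_j}\Big(e^{\ii\alpha_j}[P_l\cdot e,P_j\cdot e']+e^{\ii\alpha_l}[P_l\cdot e',P_j\cdot e]\Big),\qquad w_j=\frac{\cosh d-\sigma_l\sigma_j}{\sinh^4d},
\]
and all sums are over $j\in\fl$.

\emph{Step 2: consequences of $k\wedge\rho_{\fl,l}\equiv0$.} In this case $\mathcal M(e_3,e_+)=0$ for every $\eta_0$ and every positive orthonormal basis. Using also the basis $(e_1,-e_2,-e_3)$, we see that $\mathcal M$ vanishes on orthogonal pairs of real vectors. In particular its antisymmetric part vanishes:
\begin{equation}\label{antisym}
\sum_{j\ne l}w_jc_j^3e^{\ii\alpha_j}\big(e^{\ii\alpha_j}-e^{\ii\alpha_l}\big)\,\Xi_j^{ab}=0,\qquad\Xi_j^{ab}:=[P_l^a,P_j^b]-[P_l^b,P_j^a].
\end{equation}
Let $\mathsf z=\sigma_le^{\eta_l-\eta_0}$ and $s_j=\sigma_l\sigma_je^{\eta_j-\eta_l}$. Note that $s_j\ne\pm1$ for $j\ne l$. Then
\[
c_j=\sigma_j\frac{s_j^2\mathsf z^2+1}{2s_j\mathsf z},\qquad e^{\ii\alpha_j}=\frac{s_j\mathsf z+\ii}{s_j\mathsf z-\ii},\qquad w_j=\frac{8\sigma_l\sigma_js_j^3}{(s_j-1)^2(s_j+1)^4}.
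\]
After we remove the common factor $-2\ii\sigma_l\mathsf z^{-2}(\mathsf z-\ii)^{-1}$, equation \eqref{antisym} becomes
\[
\sum_{j\ne l}\frac{(s_j\mathsf z+\ii)^4(s_j\mathsf z-\ii)}{(s_j+1)^4(s_j-1)}\,\Xi_j^{ab}=0 .
\]
The left side is a polynomial in $\mathsf z$ which vanishes on a half-line. It therefore vanishes at $\mathsf z=\ii$, where every fraction equals $\ii$. Hence $\sum_{j\ne l}\Xi_j^{ab}=0$. With $P'=\sum_{j\ne l}P_j$, this says that $[P_l^a,P'^b]=[P_l^b,P'^a]$ for all $a,b$.

This condition is invariant under linear changes of the index $a$. We may thus identify $\g$ with $(\R^3,\times)$ and assume that $P_l^a$ is the standard basis vector $f_a$. The equations $f_a\times P'^b=f_b\times P'^a$ first give $P'^a=\mu_af_a$, and then $\mu_a+\mu_b=0$ for $a\ne b$. So $P'=0$.

\emph{Step 3: conclusion.} If $k\wedge\rho_{\fl,l}\equiv0$ for every $l\in\fl$, then every $P_l$ equals $\sum_{j\in\fl}P_j$. Since $\fl$ contains at least two velocities, all $P_l$ vanish. This is a contradiction.
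\end{proof}

Let $\varpi_j=-n\cdot U_j>0$. Let $\cV$ be the space of polynomials in $\log\varpi_1,\dots,\log\varpi_N$ whose coefficients are rational functions of $\omega$. It contains the tail coefficients of homogeneous multipole sources on the rays.

\begin{lemma}\label{lem:notinV}
Some scalar component of $\Theta|_O$ does not belong to $\cV$.
\end{lemma}

\begin{proof}
The function $|\bk_\fl|^2$ is rational. It has exactly two zeros on $\Sph^3$, both nondegenerate, and they determine $\fl$. Hence neither $|\bk_\fl|$ nor $|\bk_\fl|/|\bk_{\fl'}|$, for $\fl\ne\fl'$, is rational. It follows that $1$ and the square roots $|\bk_\fl|$ are linearly independent over the rational functions. Let $\mathbb K$ be the field they generate over the rational functions.

Select from the $\log\varpi_j$ a maximal subset which is linearly independent modulo constants. We claim that these logarithms and all the $\vartheta_{\fl,j}$ are algebraically independent over $\mathbb K$. Each of them is a constant multiple of the logarithm of an element of $\mathbb K$. Also
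\[
d\vartheta_{\fl,j}=\operatorname{sech}(\eta_j-\eta_0)\,d\eta_0=|\bk_\fl|\,\varpi_j^{-1}d\eta_0 ,
\]
and $d\eta_0$ is a nonzero rational $1$-form.

If the claim fails, then by Theorem~\ref{thm:KO} a nontrivial linear combination of these functions lies in $\mathbb K$. Such a combination is constant, because along any algebraic curve it grows at most logarithmically and so has no poles. Differentiate it, and use the independence of the square roots. For each $\fl$ we get $\sum_{j\in\fl}\mu_j\operatorname{sech}(\eta_j-\eta_0)=0$, where $\mu_j$ is the coefficient of $\vartheta_{\fl,j}$. The $\eta_j$ are distinct, so all $\mu_j$ vanish. Then the coefficients of the logarithms vanish too. This proves the claim.

By \eqref{Theta} and Lemma~\ref{lem:algebra}, some $\vartheta_{\fl,l}$ has a nonzero coefficient in $\Theta$. The lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{prop:nonzero}}
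Let $\tilde\phi(z,\omega)=\int\phi(s,\omega)s^{z-1}ds$ be the Mellin transform. For $|\alpha|\le5$ and $1\le j\le N$, define functionals on $C_c^\infty(O)$ by
\[
\Lambda_{j,\alpha}(z)\beta=\int n^\alpha\varpi_j^{-z-|\alpha|}\beta\,d\omega .
\]
The Mellin transform of $s\mapsto s^{|\alpha|}\pa^\alpha\Phi(sU_j)$ is a polynomial in $z$ times $\Lambda_{j,\alpha}(z)\tilde\phi(z)$. So $\Phi$ vanishes to the required order on the rays if all $\Lambda_{j,\alpha}(z)\tilde\phi(z)$ vanish identically.

Choose a maximal subfamily $\Lambda_1,\dots,\Lambda_r$ which is linearly independent over the meromorphic functions of $z$. Choose real $\beta_1,\dots,\beta_r\in C_c^\infty(O)$ such that the matrix $\mathsf M(z)=(\Lambda_a(z)\beta_b)$ has determinant $\mathsf D(z)\not\equiv0$. Let $\nu_0\ge0$ be the order of vanishing of $\mathsf D$ at $z=-3$.

Let $\Theta_0$ be a component of $\Theta$ outside $\cV$. The kernels of the finitely many functionals $\pa_z^i\Lambda_a(-3)$, $0\le i\le\nu_0$, belong to $\cV$. So there is a real $\beta\in C_c^\infty(O)$ which they all annihilate and which satisfies $\int\beta\,\Theta_0\ne0$. Put
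\[
\beta_*(z)=(z+3)^{-\nu_0}\Big(\mathsf D(z)\beta-\sum_{a,b}\big(\operatorname{adj}\mathsf M(z)\big)_{ba}\big(\Lambda_a(z)\beta\big)\beta_b\Big).
\]
This function is entire, and $\beta_*(-3)$ is a nonzero multiple of $\beta$. It satisfies $\Lambda_a(z)\beta_*(z)=0$ for each $a$. By maximality, $\Lambda_{j,\alpha}(z)\beta_*(z)=0$ for all $j$ and $\alpha$.

By the Paley--Wiener theorem, the coefficients of $\beta_*(z)$ are Mellin transforms of compactly supported distributions on $(0,\infty)$. Take a nonzero $\psi\ge0$ in $C_c^\infty(0,\infty)$, and define $\phi$ by
\[
\tilde\phi(z)=(z-1)\tilde\psi(z)\beta_*(z).
\]
If $\psi$ is supported far enough to the right, then $\phi\in C_c^\infty((2,\infty)\times O)$. Also $\int\phi\,ds=\tilde\phi(1)=0$. Thus $\Phi$ is admissible. By Lemma~\ref{lem:formula}, a component of $I_{\mu\nu}(\Phi)$ equals $12\int\tilde\phi(-3)\Theta_0\,d\omega\ne0$.\qed

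\section{Finalizing the proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Existence is part of Proposition~\ref{prop:decay}. Suppose that \eqref{mainbound} fails for every $c$ and $R_0$. Then there are solutions and numbers $R_n\to\infty$, $R_n\le L_n^{\delta/10}$, with $R_n^8\cE_n(R_n)\to0$. Along a subsequence, Lemma~\ref{lem:limit} produces dipoles $p_j$ conjugate to those of the $Q_j$. The components of each of them span $\g$. By Proposition~\ref{prop:test}, $I_{\mu\nu}(\Phi)=0$ for every admissible $\Phi$. This contradicts Proposition~\ref{prop:nonzero}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
We may assume $\delta\le1$. Let $L$ be large and $r\ge2L$. The set $\{t=L,\ |x|\ge r\}$ lies in the domain of dependence of $\{t=r/2,\ |x|\ge r/2\}$, so its energy is $\mathcal O(r^{-2-2\delta})$. Summing over dyadic $r$ gives $d_{1+\delta/2}(L)=\mathcal O(L^{-\delta/2})$. We apply Theorem~\ref{thm:main} with $\delta/2$ in place of $\delta$, and let $L\to\infty$. For a pure multi-soliton as $t\to-\infty$, the energy in $|x|\ge|t|$ tends to zero, which the lower bound excludes.
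\end{proof}

\appendix
\section{Results from previous work}

\begin{theorem}[Uhlenbeck \cite{U1}; see also \cite{We}]\label{thm:Uhl}
There is $\eps_0>0$ such that the following hold.
\begin{enumerate}
\item[(i)] A locally Lipschitz connection on $\R^4$ with $\|F\|_2\le\eps_0$ has a gauge in which $d^*A=0$ and $\|A\|_4+\|\nabla A\|_2\lesssim\|F\|_2$.
\item[(ii)] A smooth connection on $\Sph^3$ with $\|F\|_2\le\eps_0$ has a gauge in which $\|A\|_{H^1}\lesssim\|F\|_2$.
\end{enumerate}
These gauges are smooth wherever the connection is smooth.
\end{theorem}

Part (i) is the Coulomb gauge theorem on balls, applied to an exhaustion of $\R^4$. For (ii), weak compactness shows that the connection is close to the trivial one, since $\Sph^3$ is simply connected. One then passes to the Coulomb gauge and uses that $\Sph^3$ has no harmonic $1$-forms.

\begin{theorem}[Oh--Tataru \cite{OT1}]\label{thm:OT}
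There is $\eps_*>0$ with the following property. Let smooth data satisfying the Gauss constraint be given at time $t_0$ on $\mathcal X$, a ball or $\R^4$. Suppose that their energy in the intersection of $\mathcal X$ with any ball of radius $r$ is at most $\eps_*$. Then \eqref{YM} has a unique smooth solution in the temporal gauge on the part $|t-t_0|<r$ of the domain of dependence of $\mathcal X$.
\end{theorem}

By uniqueness, the solutions on overlapping domains of dependence patch together.

\begin{theorem}[Kolchin--Ostrowski \cite{Ko}]\label{thm:KO}
Let $\mathbb K\supset\mathbb C$ be a field of meromorphic functions on a connected open set, closed under partial differentiation. Let $f_1,\dots,f_r$ be analytic functions whose first derivatives lie in $\mathbb K$. If they are algebraically dependent over $\mathbb K$, then a nontrivial linear combination of them with constant coefficients lies in $\mathbb K$.
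\end{theorem}

\end{document}
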